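\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\geq{\geqslant}
\def\leq{\leqslant}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title{Hyperbolic metrics have least volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Schoen's conjecture that, on a closed hyperbolic manifold of any dimension $n\geq 3$, every metric with scalar curvature at least $-n(n-1)$ has at least the hyperbolic volume. The inequality extends to maps of non-zero degree, and to all compact locally symmetric spaces of non-compact type. It implies that a convex core with no bending has least volume among all metrics with this scalar curvature bound and with mean convex boundary.
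\end{abstract}

\maketitle

Let $N$ be a compact hyperbolic manifold of dimension $n\geq3$ whose boundary is totally geodesic, and possibly empty. We compare its volume with that of other metrics on the same manifold.

The first competitors are themselves hyperbolic. When its boundary is not empty, $N$ is the convex core of a complete hyperbolic manifold with fuchsian ends. In dimension 3 this complete metric can be deformed, and the boundary of the convex core then bends along a measured geodesic lamination. Thurston conjectured that the bending of a convex core determines the metric. This was proved by Bonahon \cite{Bon2} for quasifuchsian metrics close to the fuchsian ones, and by Dular and Schlenker \cite{DS1} for all non-fuchsian convex cocompact metrics; see also \cite{DS2}. Bending also costs volume. Bonahon \cite{Bon1} showed that an unbent convex core locally minimizes the volume among convex cores, and Storm \cite{Sto} showed that this minimum is global.

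Agol, Storm and Thurston \cite{AST} discovered that the competitors need not be hyperbolic. In dimension 3, it suffices that they have scalar curvature at least $-6$ and minimal boundary. Their argument doubles the manifold, and then relies on Perelman's work on the Ricci flow \cite{Per}.

The closed case of this statement had been conjectured in all dimensions by Schoen \cite{Sch}: a metric on a closed hyperbolic $n$--manifold whose scalar curvature is at least $-n(n-1)$ should have at least the hyperbolic volume. Besson, Courtois and Gallot proved this for metrics near the hyperbolic one \cite{BCG1}, and for metrics with Ricci curvature at least $-(n-1)$ \cite{BCG2}. To our knowledge, the conjecture has remained open in every dimension $n\geq4$. We prove it here.

\begin{thm}
\label{thm:Closed}
Let $M$ and $N$ be closed connected oriented Riemannian manifolds of dimension $n\geq3$. Suppose that $N$ is hyperbolic, and that $M$ has scalar curvature $R\geq -n(n-1)$. If there is a map $M\to N$ of degree $d\neq0$, then
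$$\vol(M)\geq |d|\vol(N).$$
Equality holds exactly when this map is homotopic to a Riemannian covering.
\end{thm}

It follows that the absence of bending is characterized by volume in every dimension. We orient the mean curvature so that it is positive for the boundary of a euclidean ball.

\begin{thm}
\label{thm:Boundary}
Let $M$ and $N$ be compact connected oriented Riemannian manifolds with boundary, of dimension $n\geq3$. Suppose that $N$ is hyperbolic with totally geodesic boundary, that $M$ has scalar curvature $R\geq-n(n-1)$, and that $\partial M$ has non-negative mean curvature. If there is a map $(M,\partial M)\to(N,\partial N)$ of degree $d\neq0$, then $\vol(M)\geq|d|\vol(N)$. If equality holds, $M$ is hyperbolic with totally geodesic boundary.
\end{thm}

Both results come from a pointwise estimate, which allows more general targets. Write $R_-=\max(-R,0)$.

\begin{thm}
\label{thm:Jacobian}
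Let $M$ and $N$ be closed connected Riemannian manifolds of dimension $n\geq3$, and let $R$ be the scalar curvature of $M$. Suppose that $N$ has sectional curvature at most $-1$, or that it has non-positive sectional curvature and constant Ricci curvature $-(n-1)$. Then, for every $\varepsilon>0$, every continuous map $M\to N$ is homotopic to a smooth map $f$ such that
$$|\det df|\leq \Bigl(\frac{R_-}{n(n-1)}\Bigr)^{n/2}+\varepsilon$$
at each point of $M$.
\end{thm}

In particular, a closed Einstein manifold $N$ with non-positive sectional curvature and Ricci curvature $-(n-1)$ has Yamabe invariant $-n(n-1)\vol(N)^{2/n}$. This covers the compact locally symmetric spaces of non-compact type, in any rank, once their factors are suitably scaled. For K\"ahler--Einstein complex surfaces, this value was obtained by LeBrun \cite{LeB} from Seiberg--Witten theory.

Theorem~\ref{thm:Jacobian} is a special case of Theorem~\ref{thm:General} below, and the volume comparisons are deduced from it in Section~\ref{sect:Volume}. The idea is to start from a harmonic map, and to apply a pressure wherever its Jacobian is too large. Where $df$ is invertible, let $O$ be the isometric factor of its polar decomposition. Up to a term of order zero, we solve the system
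$$\Delta f+\dv(GO)=0,$$
where the pressure $G\geq 0$ is a non-decreasing function of the Jacobian that vanishes below the desired bound.

The proof has two parts. The first one is a Bochner inequality for the sum of $G$ and of the singular values of $df$. The coefficient of $G$ in this inequality involves the curvature of $M$ only through its scalar curvature. This bounds the pressure, however steeply it is made to depend on the Jacobian. The second part is the existence of a solution. The system is elliptic, and we solve it by a degree argument whose compactness comes from a Liouville theorem. The possible degeneracy of $df$ causes no trouble, because the pressure vanishes near every point where $O$ is undefined.

\medskip
\noindent\textbf{Acknowledgements:}
Several ingredients are borrowed. Comparing volumes through a map with bounded Jacobian is the strategy of \cite{BCG2}. The expression of the scalar curvature in an orthonormal frame is classical, and Nester \cite{Nes} used it with a different choice of frame to study positivity of energy. Another link between harmonic maps and scalar curvature was found by Stern \cite{Ste} in dimension~3. The use of concavity in Section~\ref{sect:Entire} is modelled on the Evans--Krylov theory and on its extension by Cabr\'e and Caffarelli \cite{CaC}. The decay argument that ends that section is the usual one from partial regularity theory.

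\section{The polar frame of a map}
\label{sect:Polar}

Let $f:M\to N$ be a smooth map between Riemannian manifolds of the same dimension $n$. In this section they need not be compact. We view $A=df$ as a section of $\mathrm{Hom}(TM,f^*TN)$, with its natural connection $\nabla$ and its Hilbert--Schmidt inner product. For a section $B$ of this bundle and an orthonormal frame $(e_i)$, set $\dv B=\sum_i(\nabla_iB)e_i$. The tension field of $f$ is $\Delta f=\dv A$. On functions, $\Delta$ is the trace of the hessian.

At each point there are orthonormal bases $(e_i)$ and $(u_i)$ with $Ae_i=s_iu_i$, where the $s_i\geq0$ are the \emph{singular values} of $A$. Let $K_{ij}=\langle\Rm^N(u_i,u_j)u_j,u_i\rangle$ be the corresponding sectional curvatures of $N$, and let $R$ be the scalar curvature of $M$. Set
$$\sigma=\sum_i s_i,\qquad J=\prod_i s_i=|\det A|,\qquad \rho=R-\sum_{i\neq j}K_{ij}s_is_j .$$
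Recall that $A\mapsto\sum_i\psi(s_i)$ is a convex function of $A$ whenever $\psi$ is convex and non-decreasing on $\left[0,\infty\right[$.

On the open set $U=\{J>0\}$ there is a smooth polar decomposition $A=OS$, with $Oe_i=u_i$ and $Se_i=s_ie_i$. The isometry $O$ is the gradient of $\sigma$, considered as a function of $A$. Define a vector field $\tau$ on $U$ by
$$\dv O=O\tau.$$

For a variation $H$ of $A$, write $H_{kj}=\langle He_j,u_k\rangle$. In these bases, the variation of $O$ is skew-symmetric and that of $S$ is symmetric. Differentiating $A=OS$ therefore gives
\begin{equation}
\label{eq:DO}
\bigl(DO(H)\bigr)_{kj}=\frac{H_{kj}-H_{jk}}{s_j+s_k}.
\end{equation}

The second inequality below fails for an arbitrary field of isometries. It uses the fact that $O$ comes from a map.

\begin{lem}
\label{lem:Signs}
On $U$, we have $\langle\nabla O,\nabla A\rangle\geq(\min_i s_i)\,|\nabla O|^2$ and
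$$q:=\sum_{i,j}\bigl\langle(\nabla_iO)e_j,(\nabla_jO)e_i\bigr\rangle\geq0 .$$
\end{lem}

\begin{proof}
The numbers $h^k_{ij}=\langle(\nabla_iA)e_j,u_k\rangle$ are symmetric in $i$, $j$ because $A=df$. By \eqref{eq:DO},
$$\gamma_{ijk}:=\langle(\nabla_iO)e_j,u_k\rangle=\frac{h^k_{ij}-h^j_{ik}}{s_j+s_k},$$
which is antisymmetric in $j$, $k$. Hence
$\langle\nabla O,\nabla A\rangle=\frac12\sum_{i,j,k}(s_j+s_k)\gamma_{ijk}^2$, and the first inequality follows.

Next, $q=\sum_{i,j,k}\gamma_{ijk}\gamma_{jik}$. The terms with $k=i$ or $k=j$ vanish, and those with $i=j$ are squares. Group the other terms according to the set $\{i,j,k\}$, and consider for instance $\{1,2,3\}$. The numbers
$$a=h^3_{12}-h^2_{13},\qquad b=h^1_{23}-h^3_{21},\qquad c=h^2_{31}-h^1_{32}$$
have sum zero. They are the numerators of $\gamma_{123}$, $\gamma_{231}$ and $\gamma_{312}$. With $D=(s_1+s_2)(s_2+s_3)(s_3+s_1)$, the six terms under consideration add up to
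\begin{align*}
-2(\gamma_{123}\gamma_{231}&+\gamma_{231}\gamma_{312}+\gamma_{312}\gamma_{123})\\
&=-\frac2D\bigl(ab(s_1+s_2)+bc(s_2+s_3)+ca(s_3+s_1)\bigr)\\
&=\frac2D\,(s_1a^2+s_2b^2+s_3c^2)\geq0.\qedhere
\end{align*}
\end{proof}

If the support of a function $G$ is contained in $U$, we extend $GO$ and similar expressions by zero outside of $U$.

\begin{lem}
\label{lem:Frame}
For every smooth function $G\geq0$ with support contained in $U$,
$$\bigl\langle O,\nabla\dv(GO)\bigr\rangle\leq\Delta G-\tfrac12G\rho .$$
\end{lem}

\begin{proof}
We use index notation, so that $O_i=Oe_i$ and $\nabla_jO_i=(\nabla_jO)e_i$. Since $\langle O_i,O_j\rangle=\delta_{ij}$, the components of $\tau$ have the two expressions
$$\tau_j=\sum_i\langle\nabla_iO_i,O_j\rangle=-\sum_i\langle\nabla_iO_j,O_i\rangle .$$
Take the divergence of each, and exchange the names of the indices in the second one. We obtain
$$\dv\tau=\sum_{i,j}\langle\nabla_j\nabla_iO_i,O_j\rangle+|\tau|^2,\qquad
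-\dv\tau=\sum_{i,j}\langle\nabla_i\nabla_jO_i,O_j\rangle+q .$$
The Ricci identity reads
$$\nabla_i\nabla_jO_i-\nabla_j\nabla_iO_i=\Rm^N(Ae_i,Ae_j)O_i-O\Rm^M(e_i,e_j)e_i .$$
Its inner product with $O_j$, summed over $i$ and $j$, is equal to $\rho$. Therefore
$$-2\dv\tau=\rho+q-|\tau|^2.$$

Now $\dv(GO)=O(\nabla G+G\tau)$. Consequently,
\begin{align*}
\bigl\langle O,\nabla\dv(GO)\bigr\rangle
&=\dv(\nabla G+G\tau)-\langle\tau,\nabla G+G\tau\rangle\\
&=\Delta G+G\bigl(\dv\tau-|\tau|^2\bigr)\\
&=\Delta G-\tfrac12G\bigl(\rho+q+|\tau|^2\bigr),
\end{align*}
and $q\geq0$ by Lemma~\ref{lem:Signs}.
\end{proof}

We combine this with the Bochner formula for the function $\sigma$.

\begin{prop}
\label{prop:Bochner}
Suppose that $N$ has non-positive sectional curvature, and that $\Ric^M\geq-k$ for a constant $k\geq0$. Let $G\geq0$ be smooth with support contained in $U$, and set $W=\Delta f+\dv(GO)$. Suppose that $\nabla W=PA+B$, where $P$ is a non-negative symmetric endomorphism of $f^*TN$ and where $|B|\leq b$. Then, in the sense of distributions,
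$$\Delta(\sigma+G)\geq\tfrac12G\rho+\mathbf 1_U\,(\min_is_i)\,|\nabla O|^2-k\sigma-\sqrt n\,b .$$
\end{prop}

\begin{proof}
For $\delta>0$, consider $\sigma_\delta=\tr\sqrt{\delta^2+A^*A}=\sum_i\sqrt{\delta^2+s_i^2}$. This is a smooth convex function of $A$. Its gradient $O_\delta$ sends $e_i$ to $t_iu_i$, where $t_i=s_i/\sqrt{\delta^2+s_i^2}$ lies in $[0,1]$. The standard commutation formula
$$\sum_j(\nabla_j\nabla_jA)e_i=\nabla_i\Delta f+A\Ric^M e_i-\sum_j\Rm^N(Ae_i,Ae_j)Ae_j$$
gives
$$\Delta\sigma_\delta=\langle\nabla O_\delta,\nabla A\rangle+\langle O_\delta,\nabla\Delta f\rangle+\sum_it_is_i\Ric^M(e_i,e_i)-\sum_{i\neq j}K_{ij}t_is_is_j^2 .$$
The last two terms add up to at least $-k\sigma$. In addition,
$$\langle O_\delta,\nabla W\rangle=\sum_it_is_i\langle Pu_i,u_i\rangle+\langle O_\delta,B\rangle\geq-\sqrt n\,b.$$
It follows that
$$\Delta\sigma_\delta\geq\langle\nabla O_\delta,\nabla A\rangle-\bigl\langle O_\delta,\nabla\dv(GO)\bigr\rangle-k\sigma-\sqrt n\,b .$$

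Let $\delta$ tend to $0$. Then $\sigma_\delta$ tends to $\sigma$ uniformly, and $O_\delta$ tends to $O$ smoothly on compact subsets of $U$. The first term on the right is non-negative everywhere by convexity, so Fatou's lemma applies to it. The second term vanishes outside of the support of $G$, and converges locally uniformly. Lemmas~\ref{lem:Signs} and \ref{lem:Frame} now give the result.
\end{proof}

\section{A bound for the pressure}
\label{sect:Bound}

Now assume that $M$ and $N$ are closed and connected, that $n\geq3$, and that $N$ has non-positive sectional curvature.

The number $\rho$ makes sense for every invertible linear map $A:T_xM\to T_yN$. Say that a smooth function $\lambda:M\to\left]0,\infty\right[$ is \emph{admissible} if there is a constant $c_0>0$ such that $\rho\geq2c_0$ for all $x$, $y$ and $A$ with $|\det A|\geq\lambda(x)$. We fix such a function. A \emph{pressure law} is a smooth non-decreasing function $\chi:\mathbb R\to\left[0,\infty\right[$ which vanishes on $\left]-\infty,1\right]$.

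By the theorem of Eells and Sampson \cite{EeS}, every homotopy class of maps $M\to N$ contains a smooth map $f_0$ with $\Delta f_0=0$. We fix such a map. To a section $V$ of $f_0^*TN$, associate the map $f=\exp V$, which is homotopic to $f_0$, and the section
$$W=\frac d{dt}\exp(tV)_{|t=1}$$
of $f^*TN$. Note that $|W|=|V|$. We consider the equation
\begin{equation}
\label{eq:Main}
\Delta f+\dv(GO)=W,\qquad G=\chi(J/\lambda),
\end{equation}
where the unknown is $V$. The term $W$ serves to anchor $f$ to $f_0$.

The left-hand side of \eqref{eq:Main} is the divergence of
$$\Phi(A)=A+\chi(J/\lambda)\,O.$$
This is a smooth function of $A$, since its second term vanishes near the non-invertible matrices. The system is elliptic, in the sense that its symbol is invertible.

\begin{lem}
\label{lem:Elliptic}
For every $A$ and every $\xi\neq0$, the linear map $w\mapsto D\Phi(A)(w\otimes\xi)\,\xi$ is invertible.
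\end{lem}

\begin{proof}
If $J<\lambda$, this map is multiplication by $|\xi|^2$. Otherwise, identify source and target by $O$. By \eqref{eq:DO}, the map is then
$$w\longmapsto|\xi|^2w+G\,\Pi w+\frac J\lambda\,\chi'\Bigl(\frac J\lambda\Bigr)\langle S^{-1}\xi,w\rangle\,\xi,
\qquad(\Pi w)_k=\sum_j\frac{w_k\xi_j-w_j\xi_k}{s_j+s_k}\,\xi_j .$$
The matrix $\Pi$ is symmetric and satisfies $\Pi\xi=0$. It is non-negative because
$\langle\Pi w,w\rangle=\sum_{j<k}(w_k\xi_j-w_j\xi_k)^2/(s_j+s_k)$.
Since $\chi'\geq0$, our map acts on the line $\mathbb R\xi$ by a positive scalar. On the quotient by this line it acts as $|\xi|^2+G\Pi$, which is positive definite.
\end{proof}

We will use the interior Schauder and $L^p$ theory for systems which are elliptic in this sense; see \cite{DoN} and \cite[Chap.~6]{Mor}.

\begin{prop}
\label{prop:Bound}
There is a constant $C_0$, independent of the pressure law $\chi$, such that every smooth solution of \eqref{eq:Main} satisfies $\sigma+G+|V|\leq C_0$ everywhere.
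\end{prop}

\begin{proof}
The constants in this proof depend only on $M$, $N$, $f_0$ and $c_0$.

Locally lift the homotopy $\exp(tV)$ to the universal covering of $N$. Then $W(x)=-\exp_{f(x)}^{-1}f_0(x)$, which is the gradient at $f(x)$ of the function $\frac12d(\,\cdot\,,f_0(x))^2$. Thus $\nabla W=PA+B$, where $P$ is the hessian of this function and $B=-d\bigl(\exp_{f(x)}^{-1}\bigr)\circ df_0$. Because the curvature is non-positive, $P\geq\mathrm{Id}$ and $|B|\leq b:=\max|df_0|$.

The support of $G$ is contained in $\{J\geq\lambda\}$, where $\rho\geq2c_0$. By Proposition~\ref{prop:Bochner}, the Lipschitz function $F=\sigma+G$ therefore satisfies
\begin{equation}
\label{eq:Sub}
\Delta F\geq c_0G-C(1+\sigma).
\end{equation}
Integrating over $M$, we get
\begin{equation}
\label{eq:IntG}
\int_MG\leq C\int_M(1+|A|).
\end{equation}

Now take the inner product of \eqref{eq:Main} with $W$, and integrate by parts. Since $\langle A,PA\rangle\geq|A|^2$ and $\langle O,PA\rangle\geq0$,
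$$\int_M|W|^2=-\int_M\langle A+GO,PA+B\rangle\leq-\int_M|A|^2+b\int_M\bigl(|A|+\sqrt n\,G\bigr).$$
Together with \eqref{eq:IntG}, this gives $\int_M(|W|^2+|A|^2)\leq C\int_M(1+|A|)$. Hence $\int_M|W|^2$, $\int_M|A|^2$ and $\int_MG$ are bounded, and so is $\int_MF$.

By \eqref{eq:Sub}, $\Delta(1+F)\geq-C(1+F)$. The mean value inequality for subsolutions then bounds $\max F$ in terms of $\int_MF$. Finally, the function $|V|=|W|$ is bounded in $L^2$ and has Lipschitz constant at most $\max|A|+b$, so it is bounded as well.
\end{proof}

\section{Entire solutions with bounded gradient}
\label{sect:Entire}

To control the second derivatives of solutions, we need to understand the equation obtained from \eqref{eq:Main} by rescaling. In this section, $\lambda$ is a positive constant and $\chi$ is a pressure law.

\begin{prop}
\label{prop:Liouville}
Let $f:\mathbb R^n\to\mathbb R^n$, $n\geq3$, be a smooth solution of
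$$\Delta f+\dv(GO)=0,\qquad G=\chi(J/\lambda).$$
If $A=df$ is bounded, then $f$ is affine.
\end{prop}

We first set up some notation. Choose $L$ such that $A$ takes its values in the compact convex set $\mathcal A$ of matrices whose singular values are at most $L$. Take $L$ large enough that $\eta=\lambda/(4L^{n-1})$ is less than $L$. The constants $C$, $c>0$ in this section depend only on $n$, $L$, $\lambda$ and $\chi$. They are consequently the same for all the rescaled solutions
$$f_r(x)=\bigl(f(rx)-f(0)\bigr)/r .$$

Let $\Omega=\{J>\lambda/2\}\subset\mathbb R^n$. This open set contains the supports of $G$ and of $\Delta f$, and $s_i\geq2\eta$ on $\Omega$. Define
$$\ell(s)=\begin{cases}\log s&\text{if }s\geq\eta,\\ \log\eta+(s-\eta)/\eta&\text{if }0\leq s\leq\eta,\end{cases}
\qquad\qquad v=\sum_i\ell(s_i).$$
Like $F=\sigma+G$, the quantity $v$ is a Lipschitz function of $A\in\mathcal A$. If all the $s_i$ are at least $\eta$, then $v=\log J$. Otherwise, both $J$ and $e^v$ are at most $\lambda/4$. In all cases, $G=\theta(v)$ for the smooth non-decreasing function $\theta(v)=\chi(e^v/\lambda)$. Finally, consider the smooth vector field
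$$Y=-A^{-1}\Delta f=S^{-1}\bigl(\theta'(v)\nabla v+G\tau\bigr),$$
extended by zero outside of $\Omega$. We write $B_r$ for the ball of radius $r$ centered at the origin.

\begin{lem}
\label{lem:TwoIneq}
The distribution $\mu=\Delta F$ is a non-negative measure, and $r^{2-n}\mu(B_r)$ tends to $0$ as $r$ tends to $\infty$. In addition,
\begin{gather}
\mathbf 1_\Omega|\nabla O|^2\leq C\mu,\label{eq:First}\\
\dv(\nabla v+Y)+c\,\mathbf 1_\Omega|\nabla A|^2\leq C\mu.\label{eq:Second}
\end{gather}
\end{lem}

\begin{proof}
Proposition~\ref{prop:Bochner} applies with $\rho=k=b=0$. It shows that $\mu\geq0$, and gives \eqref{eq:First}. The mean $m(r)$ of $F$ over $\partial B_r$ is bounded and non-decreasing, and
$$m(2r)-m(r)=c_n\int_r^{2r}t^{1-n}\mu(B_t)\,dt\geq c\,r^{2-n}\mu(B_r).$$
Thus $r^{2-n}\mu(B_r)$ tends to $0$.

For \eqref{eq:Second}, consider $\Psi=\sigma/\eta-v$. This is a convex function of $A$, because $s/\eta-\ell(s)$ is convex and non-decreasing. Near a matrix of $\mathcal A$ whose singular values are at least $2\eta$, it coincides with $\sigma/\eta-\log J$. At such a matrix $\eta(s_j+s_k)\leq s_js_k$, so that
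$$D^2\Psi(H,H)=\sum_{j,k}\Bigl(\frac{(H_{jk}-H_{kj})^2}{2\eta(s_j+s_k)}+\frac{H_{jk}H_{kj}}{s_js_k}\Bigr)\geq\sum_{j,k}\frac{H_{jk}^2}{s_js_k}\geq\frac{|H|^2}{L^2}.$$
Mollify $\Psi$ as a function of $A$, and pass to the limit as in the proof of Proposition~\ref{prop:Bochner}. Since $\Delta A=\nabla\Delta f$ is supported in $\Omega$, we obtain
$$\Delta\Psi\geq L^{-2}\,\mathbf 1_\Omega|\nabla A|^2+\eta^{-1}\langle O,\nabla\Delta f\rangle-\tr\bigl(A^{-1}\nabla\Delta f\bigr).$$
By Lemma~\ref{lem:Frame}, $\langle O,\nabla\Delta f\rangle\geq-\Delta G$. Because the cofactor matrix of $df$ is divergence free,
$$-\tr\bigl(A^{-1}\nabla\Delta f\bigr)=J^{-1}\dv(JY)=\dv Y+\langle\nabla v,Y\rangle$$
on $\Omega$. Also, $\langle\nabla v,Y\rangle\geq-C\,\mathbf 1_\Omega|\nabla A|\,|\nabla O|$ since $\theta'\geq0$ and $S$ is positive definite. Altogether,
$$\eta^{-1}\mu\geq\dv(\nabla v+Y)+\mathbf 1_\Omega\bigl(L^{-2}|\nabla A|^2-C|\nabla A|\,|\nabla O|\bigr).$$
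Young's inequality and \eqref{eq:First} now give \eqref{eq:Second}.
\end{proof}

Let $\overline A_r\in\mathcal A$ be the average of $A$ over $B_r$. Define the \emph{excess} $E(r)$ as the average of $|A-\overline A_r|$ over $B_r$.

\begin{lem}
\label{lem:Caccioppoli}
For every $r>0$, we have $r^{2-n}\int_{B_{r/2}}|\nabla A|^2\leq CE(r)$.
\end{lem}

\begin{proof}
By rescaling, we can assume that $r=1$. Write $\overline A=\overline A_1$ and $E=E(1)$. Note that $\int_{B_1}|A-\overline A|^2\leq CE$, because $A$ is bounded. Fix a smooth function $\zeta\geq0$ with compact support in $B_1$ and equal to $1$ on $B_{1/2}$.

Test \eqref{eq:Second} against $\zeta^2$. Since $|\Delta f|^2\leq n\mathbf 1_\Omega|\nabla A|^2$,
$$c\int\zeta^2|\Delta f|^2\leq\int(CF-v)\,\Delta(\zeta^2)+\int\langle Y,\nabla(\zeta^2)\rangle .$$
In the first integral on the right, we can subtract from $CF-v$ its value at the matrix $\overline A$. This integral is therefore at most $CE$.

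For the second one, write $Y=-\Theta(A)\Delta f$, where $\Theta$ is a Lipschitz matrix-valued function on $\mathcal A$ such that $\Theta(A)=A^{-1}$ when $J\geq\lambda$. Split $\Theta(A)$ as the sum of $\Theta(\overline A)$ and $\Theta(A)-\Theta(\overline A)$. Since $\Delta f=\dv(A-\overline A)$, an integration by parts shows that the constant part contributes at most $CE$. The other part contributes at most $C\int\zeta\,|\Delta f|\,|A-\overline A|$. By Young's inequality, we conclude that $\int\zeta^2|\Delta f|^2\leq CE$.

The lemma now follows from the elementary estimate
$$\int\zeta^2|\nabla A|^2\leq C\int\zeta^2|\Delta f|^2+C\int|\nabla\zeta|^2\,|A-\overline A|^2,$$
which is obtained by integrating by parts twice.
\end{proof}

\begin{lem}
\label{lem:BlowDown}
There is a sequence $r_k\to\infty$ such that $E(r_k)$ tends to $0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Caccioppoli}, the maps $f_r$ are bounded in $W^{2,2}_{\mathrm{loc}}$. Along some sequence $r\to\infty$, they converge to a map $f'$, weakly in $W^{2,2}_{\mathrm{loc}}$ and strongly in $W^{1,2}_{\mathrm{loc}}$. Write $A'=df'$ and $v'=v(A')$. Along this sequence, every continuous function of $df_r$ converges strongly in $L^2_{\mathrm{loc}}$, and $\nabla\bigl(v(df_r)\bigr)$ converges weakly in $L^2_{\mathrm{loc}}$ to $\nabla v'$.

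The measure $\mu$ associated to $f_r$ gives mass $r^{2-n}\mu(B_{rt})$ to the ball $B_t$, and this tends to $0$. By \eqref{eq:First}, the vector field $G\tau$ associated to $f_r$ tends to $0$ in $L^2_{\mathrm{loc}}$. We can therefore pass to the limit in the equation $\Delta f=-O(\theta'(v)\nabla v+G\tau)$ and in \eqref{eq:Second}. This gives
\begin{equation}
\label{eq:Limit}
\Delta f'=-Q(A')\nabla v',\qquad\dv\bigl(T(A')\nabla v'\bigr)\leq0,
\end{equation}
where $Q=\theta'(v)O$ and $T=\mathrm{Id}+\theta'(v)S^{-1}$ are continuous functions on $\mathcal A$.

The matrices $T(A')$ are symmetric, bounded and at least equal to $\mathrm{Id}$. Thus $v'$ is a bounded supersolution of a uniformly elliptic scalar equation on $\mathbb R^n$. Let $m$ be its essential infimum. By the weak Harnack inequality \cite[Theorem~8.18]{GiT}, the average of $v'-m$ over $B_{2r}$ is at most a constant times its essential infimum over $B_r$. This average consequently tends to $0$ as $r$ tends to $\infty$.

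The rescalings $f'_r$ are again bounded in $W^{2,2}_{\mathrm{loc}}$, by lower semicontinuity. Let $f''$ be a limit of these maps along a sequence $r\to\infty$. It satisfies the first equation of \eqref{eq:Limit}, and $v(df'')$ is the constant $m$. Therefore $f''$ is harmonic. Since its gradient is bounded, it is linear.

By a diagonal argument, $f''$ is also the limit in $W^{1,2}_{\mathrm{loc}}$ of a sequence $f_{r_k}$ with $r_k\to\infty$. Then $E(r_k)$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Liouville}]
We claim that there is a constant $\beta>0$ such that
\begin{equation}
\label{eq:Decay}
E(tr)\leq C\bigl(t+t^{-n}E(r)^\beta\bigr)E(r)
\end{equation}
for every $r>0$ and every $t\in\left]0,\frac14\right]$. We can assume that $r=1$, and we again write $\overline A=\overline A_1$ and $E=E(1)$.

On $B_{1/2}$, the $L^1$ norm of $A-\overline A$ is at most $CE$. Its $L^{2n/(n-2)}$ norm is at most $CE^{1/2}$, by Lemma~\ref{lem:Caccioppoli} and the Sobolev inequality. Fix $p$ with $1<p<n/(n-2)$. By interpolation, its $L^{2p}$ norm is at most $CE^{(1+\beta)/2}$ for some $\beta>0$. The Taylor remainder
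$$Z=\Phi(A)-\Phi(\overline A)-D\Phi(\overline A)(A-\overline A)$$
is bounded by $C|A-\overline A|^2$. Its $L^p$ norm on $B_{1/2}$ is therefore at most $CE^{1+\beta}$.

Consider the operator $\mathcal Lw=\dv\bigl(D\Phi(\overline A)\,dw\bigr)$. It has constant coefficients and, by Lemma~\ref{lem:Elliptic}, it is elliptic uniformly in $\overline A\in\mathcal A$. The equation $\dv\Phi(A)=0$ says that $w(x)=f(x)-\overline Ax$ satisfies $\mathcal Lw=-\dv Z$. The Calder\'on--Zygmund inequality provides a solution $w_1$ of $\mathcal Lw_1=-\dv(\mathbf 1_{B_{1/2}}Z)$ with $\|dw_1\|_{L^p}\leq CE^{1+\beta}$. The difference $w_2=w-w_1$ satisfies $\mathcal Lw_2=0$ on $B_{1/2}$, so that
$$\sup_{B_{1/4}}|\nabla dw_2|\leq C\|dw_2\|_{L^1(B_{1/2})}\leq CE .$$
Hence the average over $B_t$ of $|A-\overline A-dw_2(0)|$ is at most $CtE+Ct^{-n}E^{1+\beta}$. This proves \eqref{eq:Decay}.

Fix $t$ such that $Ct\leq\frac12$ in \eqref{eq:Decay}. If $E(r)$ is small enough, we obtain by induction that $E(t^jr)\leq E(r)$ for every $j\geq0$. It follows that $E(r')\leq2t^{-n}E(r)$ for every $r'\leq r$. Applying this to the sequence of Lemma~\ref{lem:BlowDown}, we see that $E(r')=0$ for every $r'$. Thus $A$ is constant.
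\end{proof}

\section{Realizing small Jacobians}
\label{sect:Existence}

We return to the closed manifolds $M$ and $N$, the admissible function $\lambda$ and the harmonic map $f_0$ of Section~\ref{sect:Bound}. Fix a pressure law $\chi$. Let $\mathcal Z$ be the set of pairs $(t,V)$ where $t\in[0,1]$ and where $V$ is a smooth solution of \eqref{eq:Main} for the pressure law $t\chi$.

\begin{lem}
\label{lem:Compact}
The set $\mathcal Z$ is compact for the $\mathrm C^2$ topology.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:Bound}, $V$ and $df$ are uniformly bounded on $\mathcal Z$. Therefore $V$ and $W$ are bounded in $\mathrm C^1$. If $\nabla df$ is also uniformly bounded, then \eqref{eq:Main} is a linear elliptic system for $f$ whose coefficients and right-hand side are uniformly Lipschitz. The Schauder estimates give a bound in $\mathrm C^{2,\alpha}$, and the lemma follows.

Suppose that there is a sequence $(t_k,V_k)\in\mathcal Z$ for which $m_k=\max|\nabla df_k|$ tends to $\infty$, and let this maximum be attained at $x_k$. We can assume that $t_k$ tends to $t$ and that $x_k$ tends to $x$. Multiply the metrics of both $M$ and $N$ by $m_k^2$, and use normal coordinates centered at $x_k$ and $f_k(x_k)$. The rescaled metrics converge smoothly to the euclidean metric on compact sets. The singular values of $df_k$ are unchanged, the right-hand side of \eqref{eq:Main} now tends to $0$ in $\mathrm C^1$, and $|\nabla df_k|\leq1$ with equality at the origin.

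By the Schauder estimates, the rescaled maps are bounded in $\mathrm C^{2,\alpha}$ on compact sets. A subsequence converges in $\mathrm C^2_{\mathrm{loc}}$ to a map $f:\mathbb R^n\to\mathbb R^n$ with bounded gradient and with $|\nabla df(0)|=1$. This map solves the equation of Proposition~\ref{prop:Liouville} for the pressure law $t\chi$ and the constant $\lambda(x)$, and it is smooth by elliptic regularity. It must then be affine, a contradiction.
\end{proof}

\begin{prop}
\label{prop:Existence}
For every pressure law $\chi$, Equation~\eqref{eq:Main} has a smooth solution.
\end{prop}

\begin{proof}
Fix $p>n$, and consider the map
$$\mathcal F:[0,1]\times W^{2,p}(f_0^*TN)\longrightarrow L^p(f_0^*TN)$$
which sends $(t,V)$ to the section $\Delta f+t\dv\bigl(\chi(J/\lambda)O\bigr)-W$, parallel transported back to $f_0$ along the geodesics $s\mapsto\exp(sV)$. In local coordinates it has the form
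$$a(t,x,V,\nabla V)\nabla^2V+b(t,x,V,\nabla V)$$
with $a$ and $b$ smooth. Since $W^{2,p}$ embeds in $\mathrm C^1$, the map $\mathcal F$ is smooth. The exponential map of $N$ has no critical points, so Lemma~\ref{lem:Elliptic} shows that the partial derivative $D_V\mathcal F$ is everywhere elliptic. Its leading coefficients are continuous and its lower order terms are compact, so it is Fredholm. By elliptic regularity, $\mathcal F^{-1}(0)=\mathcal Z$. This set is compact by Lemma~\ref{lem:Compact}.

Consider $t=0$, where the equation is $\Delta f=W$. In the universal covering of $N$, the squared distance is a convex function of the pair of points. Because $f_0$ is harmonic, a solution therefore satisfies
$$\tfrac12\Delta|V|^2\geq\langle W,\Delta f\rangle=|V|^2.$$
Thus $V=0$ is the only solution. At this solution, $D_V\mathcal F$ is the operator
$$X\longmapsto\sum_i\nabla_i\nabla_iX+\sum_i\Rm^N(X,df_0e_i)\,df_0e_i-X.$$
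It is self-adjoint and negative definite, hence invertible. By connectedness, $D_V\mathcal F$ has index $0$ everywhere.

Suppose that $\mathcal Z$ has no point with $t=1$. Fredholm maps are locally proper \cite{Sma}, so $\mathcal Z$ has an open neighborhood $\mathcal U$ on whose closure $\mathcal F$ is proper. For $y$ close enough to $0$, the compact set $\mathcal F^{-1}(y)\cap\overline{\mathcal U}$ is then contained in $\mathcal U$ and is disjoint from $\{t=1\}$. By properness and the inverse function theorem, it meets $\{t=0\}$ in exactly one point, at which $D_V\mathcal F$ is invertible. By the Sard--Smale theorem \cite{Sma}, we can choose $y$ to be a regular value of $\mathcal F$. We obtain a compact 1--dimensional manifold with exactly one boundary point, which is impossible.
\end{proof}

\begin{thm}
\label{thm:General}
Let $M$ and $N$ be closed connected Riemannian manifolds of dimension $n\geq3$, where $N$ has non-positive sectional curvature, and let $\lambda$ be an admissible function. Then, for every $\varepsilon>0$, every continuous map $M\to N$ is homotopic to a smooth map $f$ with $|\det df|<(1+\varepsilon)\lambda$.
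\end{thm}

\begin{proof}
Let $f_0$ be a harmonic map in the given homotopy class, and let $C_0$ be the constant of Proposition~\ref{prop:Bound}. Since $C_0$ does not depend on the pressure law, we can choose $\chi$ such that $\chi(1+\varepsilon)>C_0$. The solution provided by Proposition~\ref{prop:Existence} satisfies $\chi(J/\lambda)=G\leq C_0$. Therefore $J<(1+\varepsilon)\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Jacobian}]
Under either hypothesis on $N$, every invertible linear map $T_xM\to T_yN$ satisfies
$$-\sum_{i\neq j}K_{ij}s_is_j\geq n(n-1)J^{2/n}.$$
When $K_{ij}\leq-1$, this follows from the inequality between arithmetic and geometric means. In the Einstein case, apply the same inequality with the weights $-K_{ij}/\bigl(n(n-1)\bigr)$. These weights are non-negative and symmetric, and their sum over $j\neq i$ is $1/n$ for each $i$.

Consequently $\rho\geq R+n(n-1)J^{2/n}$. By compactness of $M$, every smooth function $\lambda$ such that
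$$\lambda>\Bigl(\frac{R_-}{n(n-1)}\Bigr)^{n/2}$$
is admissible. Choose $\lambda$ uniformly close to the right-hand side, and apply Theorem~\ref{thm:General}.
\end{proof}

\section{Comparing volumes}
\label{sect:Volume}

Let $M$ and $N$ be as in Theorem~\ref{thm:Jacobian} and oriented, and consider a map $M\to N$ of degree $d$. Every smooth map $f$ in its homotopy class satisfies $\int_M|\det df|\geq|d|\vol(N)$. Letting $\varepsilon$ tend to $0$, we obtain
\begin{equation}
\label{eq:Integral}
\int_MR_-^{n/2}\geq\bigl(n(n-1)\bigr)^{n/2}|d|\vol(N)
\end{equation}
for every metric on $M$.

For the equality cases we need the classical first variation of the left-hand side. Let $g$ be a metric with constant scalar curvature $R<0$ on a compact manifold $M$, and let $h$ be a variation of $g$. If $M$ has boundary, let $\mathrm{II}$ be its second fundamental form and let $\dot H$ be the variation of its mean curvature $H=\tr\mathrm{II}$. The variation of $\int_MR_-^{n/2}$ is then a positive multiple of
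\begin{equation}
\label{eq:Variation}
\int_M\Bigl\langle\Ric-\frac Rn\,g,\,h\Bigr\rangle+\int_{\partial M}\bigl(2\dot H+\langle\mathrm{II},h\rangle\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:Closed}]
The inequality is immediate from \eqref{eq:Integral}, and it is an equality for a Riemannian covering.

Conversely, suppose that $\vol(M)=|d|\vol(N)$. By \eqref{eq:Integral}, $R$ is the constant $-n(n-1)$, and the metric of $M$ minimizes $\int_MR_-^{n/2}$. By \eqref{eq:Variation}, its Ricci curvature is constant and equal to $-(n-1)$. Bishop's inequality then shows that the volume entropy $\mathrm{ent}(M)$ is at most $n-1$.

We now use the main theorem of \cite{BCG2}. It states that $\mathrm{ent}(M)^n\vol(M)\geq(n-1)^n|d|\vol(N)$ and that, if equality holds and $n\geq3$, the map is homotopic to a covering which is a local homothety. Equality does hold here, and the relation between the volumes forces the ratio of the homothety to be $1$.
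\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Boundary}]
We first extend \eqref{eq:Integral} to every metric on $M$ with $H\geq0$, by the usual doubling argument. The double $DN$ is closed and hyperbolic, and the given map induces a map $DM\to DN$ of degree $d$.

Near $\partial M$, write the metric as $dr^2+g_r$, where $r$ is the distance to the boundary. The level sets of $r$ have mean curvature $H_r=-\frac12\tr_{g_r}\partial_rg_r\geq-Cr$. The doubled metric is $dr^2+g_{|r|}$. For small $\delta>0$, replace it by $dr^2+g_{\varphi(r)}$, where $\varphi$ is smooth and even, is equal to $|r|$ when $|r|\geq\delta$, and satisfies $0\leq\varphi''\leq C/\delta$. On the collar $\{|r|\leq\delta\}$, the new metric has scalar curvature
$$2\varphi''(r)H_{\varphi(r)}+O(1),$$
which is bounded from below independently of $\delta$. The volume of this collar tends to $0$ with $\delta$. Applying \eqref{eq:Integral} to these smooth metrics on $DM$ and passing to the limit, we obtain \eqref{eq:Integral} for $M$ and $N$. In particular, $\vol(M)\geq|d|\vol(N)$ when $R\geq-n(n-1)$.

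In the case of equality, $R=-n(n-1)$ and the metric minimizes $\int_MR_-^{n/2}$ among all metrics with $H\geq0$. Variations supported in the interior show that it is Einstein. Any variation of the metric of $\partial M$ extends to a deformation of the metric of $M$ which keeps $H$ fixed. Indeed, one can correct an arbitrary extension by a conformal factor which is equal to $1$ on $\partial M$ and has a suitable normal derivative. By \eqref{eq:Variation}, it follows that $\mathrm{II}=0$.

The doubled metric is now Einstein and of class $\mathrm C^2$, and is therefore smooth in harmonic coordinates \cite{DeK}. By the equality case of Theorem~\ref{thm:Closed}, it is hyperbolic.
\end{proof}

It remains to justify the value of the Yamabe invariant stated after Theorem~\ref{thm:Jacobian}. Let $N$ be an Einstein manifold as in that theorem. A map homotopic to the identity is surjective, so \eqref{eq:Integral} holds with $d=1$ for every metric on $N$, whether or not $N$ is orientable. Apply it to a minimizer of the Yamabe functional in an arbitrary conformal class, which has constant scalar curvature. This shows that the Yamabe constant of every conformal class is at most $-n(n-1)\vol(N)^{2/n}$. The class of the Einstein metric attains this value, because a metric of constant negative scalar curvature minimizes the Yamabe functional in its conformal class.

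\medskip

Theorem~\ref{thm:General} also has content when the target is flat. If $M$ has positive scalar curvature, every positive constant is admissible. Thus a closed oriented manifold with positive scalar curvature admits no map of non-zero degree to a closed oriented manifold with non-positive sectional curvature. This statement goes back to Gromov and Lawson \cite{GrL} in the spin case, and to Schoen and Yau \cite{SY1}\cite{SY2} for the torus. The proof given here uses neither spinors nor minimal hypersurfaces, and is the same in all dimensions $n\geq 3$.

We have identified the case of equality only for real hyperbolic targets. For the other targets of Theorem~\ref{thm:Jacobian}, the argument above shows that a metric with $R\geq-n(n-1)$ and volume $|d|\vol(N)$ is Einstein. To go further one would like to let $\lambda$ tend to $1$ in \eqref{eq:Main}, but the bound that we proved in Proposition~\ref{prop:Bound} degenerates in this limit.

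\begin{thebibliography}{BCG2}

\bibitem[AST]{AST}
Ian Agol, Peter A. Storm, William P. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken $3$--manifolds}, J. Amer. Math. Soc. \textbf{20} (2007), pp.~1053--1077.

\bibitem[BCG1]{BCG1}
G\'erard Besson, Gilles Courtois, Sylvestre Gallot, \emph{Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. \textbf{103} (1991), pp.~417--445.

\bibitem[BCG2]{BCG2}
\bysame, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), pp.~731--799.

\bibitem[Bo1]{Bon1}
Francis Bonahon, \emph{A Schl\"afli-type formula for convex cores of hyperbolic $3$--manifolds}, J. Differential Geom. \textbf{50} (1998), pp.~25--58.

\bibitem[Bo2]{Bon2}
\bysame, \emph{Kleinian groups which are almost fuchsian}, J. Reine Angew. Math. \textbf{587} (2005), pp.~1--15.

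\bibitem[CaC]{CaC}
Xavier Cabr\'e, Luis A. Caffarelli, \emph{Interior $C^{2,\alpha}$ regularity theory for a class of nonconvex fully nonlinear elliptic equations}, J. Math. Pures Appl. \textbf{82} (2003), pp.~573--612.

\bibitem[DeK]{DeK}
Dennis M. DeTurck, Jerry L. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981), pp.~249--260.

\bibitem[DoN]{DoN}
Avron Douglis, Louis Nirenberg, \emph{Interior estimates for elliptic systems of partial differential equations}, Comm. Pure Appl. Math. \textbf{8} (1955), pp.~503--538.

\bibitem[DS1]{DS1}
Bruno Dular, Jean-Marc Schlenker, \emph{Convex co-compact hyperbolic manifolds are determined by their pleating lamination}, arXiv:2403.10090, 2024.

\bibitem[DS2]{DS2}
\bysame, \emph{Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core}, arXiv:2612.00396, 2026.

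\bibitem[EeS]{EeS}
James Eells, Joseph H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964), pp.~109--160.

\bibitem[GiT]{GiT}
David Gilbarg, Neil S. Trudinger, \emph{Elliptic partial differential equations of second order}, second edition, Grundlehren der Math. Wiss. \textbf{224}, Springer-Verlag, 1983.

\bibitem[GrL]{GrL}
Mikhael Gromov, H. Blaine Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{58} (1983), pp.~83--196.

\bibitem[LeB]{LeB}
Claude LeBrun, \emph{Four-manifolds without Einstein metrics}, Math. Res. Lett. \textbf{3} (1996), pp.~133--147.

\bibitem[Mor]{Mor}
Charles B. Morrey, \emph{Multiple integrals in the calculus of variations}, Grundlehren der Math. Wiss. \textbf{130}, Springer-Verlag, 1966.

\bibitem[Nes]{Nes}
James M. Nester, \emph{A positive gravitational energy proof}, Phys. Lett. A \textbf{139} (1989), pp.~112--114.

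\bibitem[Per]{Per}
Grisha Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109, 2003.

\bibitem[Sch]{Sch}
Richard M. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, in: \emph{Topics in calculus of variations}, Lecture Notes in Math. \textbf{1365}, Springer-Verlag, 1989, pp.~120--154.

\bibitem[SY1]{SY1}
Richard M. Schoen, Shing-Tung Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), pp.~159--183.

\bibitem[SY2]{SY2}
\bysame, \emph{Positive scalar curvature and minimal hypersurface singularities}, arXiv:1704.05490, 2017.

\bibitem[Sma]{Sma}
Stephen Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. \textbf{87} (1965), pp.~861--866.

\bibitem[Ste]{Ste}
Daniel L. Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. \textbf{122} (2022), pp.~259--269.

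\bibitem[Sto]{Sto}
Peter A. Storm, \emph{Minimal volume Alexandrov spaces}, J. Differential Geom. \textbf{61} (2002), pp.~195--225.

\end{thebibliography}
\end{document}
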